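\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Effective bounds for Lagrangian fibrations of symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
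We bound the polarizations of Lagrangian fibrations over $\P^n$ on possibly singular irreducible symplectic varieties. We assume a primitivity condition that always holds in the smooth case. Up to a constant independent of $n$, the monodromy on the kernel of the polarization is unipotent. This yields effective boundedness: for $b_2\geq5$ the variety deforms to one with an ample Weil divisor of volume at most $e^{Cn^3}$. For Hyperkähler manifolds with an isotropic class the bound is $n^{Cn}$, which is optimal up to the absolute constant $C$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Hyperkähler} (HK) manifold is a simply connected compact Kähler manifold whose holomorphic $2$-forms are the multiples of one symplectic form. Its singular counterparts, the \emph{irreducible symplectic varieties}, play the same role in the decomposition of singular varieties with trivial canonical class.

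Ríos Ortiz \cite{RO} showed that the known HK manifolds have only two Riemann-Roch polynomials in each dimension. For OG10 he read the polynomial off a Lagrangian fibration with principally polarized fibers, and this argument was extended in \cite{DHMV}. For an arbitrary Lagrangian fibration the leading coefficient is governed by two unknown quantities. One is the type of the primitive polarization of the fibers. The other is the least multiple of this polarization that extends to the total space. Sawon's finiteness theorem \cite{Saw16} takes the polarization as given. Engel, Filipazzi, Greer, Mauri and Svaldi \cite[Theorem B]{EFGMS} proved that Lagrangian fibered symplectic varieties of fixed dimension form finitely many deformation classes, with no explicit bound.

The main result of this paper (cf.\ Theorem \ref{thm:main}) bounds both quantities for fibrations over $\P^n$, allowing the total space to be singular. Its core is a statement independent of $n$: at every prime $p>61$ the monodromy on the kernel of the polarization is unipotent, and at the other primes the failure is uniformly bounded. It implies an effective form of the finiteness theorem for these varieties (cf.\ Theorem \ref{thm:volume}).

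The proof takes place in the parabolic cohomology of a general line in the base. Fu, Wang and Zheng \cite{FWZa,FWZb} used this space to bound $b_2$ of HK manifolds. They bounded its dimension by Zarhin's trick, showed that its variable part has finite irreducible monodromy, and found roots in it coming from tangent lines to the discriminant. We apply the Cauchy--Schwarz inequality to such short classes in order to control the \emph{integral} structure of the fibers. Hyperplanes in the discriminant have no tangent lines and need a separate local study.

The key ideas of a classification of HK manifolds with $b_2\geq5$, by means of the Radon transform, are described in a note in \cite{JS}. For those manifolds a classification gives much more than our bounds. We do not use it. Our results also cover singular varieties, where further polarization types occur, and manifolds with $b_2=4$ that have an isotropic class.

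We do not determine the Riemann-Roch polynomials themselves. We also say nothing about bases other than $\P^n$, or about anisotropic Beauville-Bogomolov forms.

\section{Preliminaries}

Let $X$ be a projective irreducible symplectic variety of dimension $2n\geq4$ with $\Q$-factorial terminal singularities, and let $\sigma$ be its symplectic form. The singularities of $X$ are rational and have codimension at least $4$, and $H^*(X,\O_X)=\CC[\bar\sigma]/(\bar\sigma^{n+1})$. The primitive Beauville-Bogomolov form $q$ satisfies the Fujiki relation
\[
\int_X\alpha^{2n}=c_X\,q(\alpha)^n .
\]
We refer to \cite{BL} for the deformation theory of $X$.

Let $\pi:X\to\P^n$ be a Lagrangian fibration. All components of all fibers are Lagrangian, and the general fiber $A$ is an abelian variety \cite{Schw}. Let $F$ be the pullback of the hyperplane class. Throughout the paper we assume:
\begin{equation}\label{eq:star}
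H^2(X_\reg,\Z)/\Z F\ \text{ is torsion-free.}
\end{equation}

Put $\Lambda=H_1(A,\Z)$ and $V=\Lambda\otimes\Q$. Let $\theta$ be the primitive polarization of $A$ proportional to the restriction of an ample class. We view it as an alternating form on $\Lambda$, of type $(1,d_2,\dots,d_n)$ and degree $d=d_2\cdots d_n$. It identifies $\Lambda^\vee=H^1(A,\Z)$ with a lattice in $V$. The \emph{polarization kernel} is $K=\Lambda^\vee/\Lambda$, a group of order $d^2$.

Let $\Delta\subset\P^n$ be the discriminant divisor, $\Gamma\subset\mathrm{Sp}(V)$ the monodromy group and $I\subset\Z[\Gamma]$ the augmentation ideal.

\begin{exmp}\label{exmp:smooth}
If $X$ is smooth, then \eqref{eq:star} holds by \cite{KOS,KV}. Generalized Kummer varieties have fibrations of type $(1,\dots,1,n+1)$. Hence the exponent of $K$ is not bounded independently of $n$.
\end{exmp}

\begin{exmp}
Condition \eqref{eq:star} holds if $X_\reg$ is simply connected and $\pi$ has a rational section. Singular fibrations with nontrivial monodromy on $K$ arise from relative Prym varieties, as in \cite{MT}. There the type is $(1,\dots,1,2,\dots,2)$, and $K$ is the $2$-torsion of the Jacobian of the quotient curve.
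\end{exmp}

The letter $C$ denotes an effectively computable absolute constant, which may change from line to line. We set
\[
M=6\cdot120^2,\qquad N_1=36M\cdot\lcm(1,\dots,64),\qquad N_0=6MN_1 .
\]

\begin{thm}\label{thm:main}
Let $\pi:X\to\P^n$ be as above.
\begin{enumerate}
\item We have $N_0\,I^2K=0$, and $K^\Gamma$ has index at most $C^n$ in $K$. If $\Delta$ contains no hyperplane, then $N_0\,IK=0$.
\item We have $d\leq e^{Cn^3}$. If $X$ is smooth, then $d\leq C^n\,n!$.
\item Some class in $H^2(X_\reg,\Z)$ restricts to $m\theta$ on $A$, with $0<m\leq n^C$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:volume}
\leavevmode
\begin{enumerate}
\item If $X$ is as above and $b_2(X)\geq5$, then a locally trivial deformation of $X$ carries an ample Weil divisor $L$ with $L^{2n}\leq e^{Cn^3}$.
\item Let $X$ be any HK manifold of dimension $2n\geq4$ with a nonzero isotropic class in $H^2(X,\Z)$, for instance one with $b_2\geq5$. Then a deformation of $X$ carries an ample line bundle $L$ with $L^{2n}\leq n^{Cn}$. In particular $c_X\leq n^{Cn}$.
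\end{enumerate}
\end{thm}

The second bound has the right shape, because an ample line bundle on a manifold of $K3^{[n]}$-type has degree at least $(2n)!/n!\geq n^n$. Theorem \ref{thm:main} is the union of Propositions \ref{prop:kernel}--\ref{prop:index}. Theorem \ref{thm:volume} is deduced at the end of Section \ref{sec:index}.

\section{Abelian fibrations over a line}\label{sec:line}

The fibration persists along small locally trivial deformations that preserve $F$ and an ample class \cite[Corollary A.4]{EFGMS}. These deformations preserve the topology of $X$ and our hypotheses. They can only enlarge $\Gamma$, and they do not create a hyperplane in $\Delta$. So in proving Theorem \ref{thm:main} we may and do assume that \emph{$X$ has Picard number two}. Then
\[
H^2(X,\Q)=\Q F\oplus\Q\Theta\oplus H^2_\tr ,
\]
where $\Theta$ is a rational ample class restricting to $\theta$, and $H^2_\tr$ is a simple Hodge structure containing $\sigma$. The fibers are Lagrangian, so $H^2_\tr$ restricts to zero on a resolution of any fiber. By weights it restricts to zero on the fiber itself.

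We fix a general plane $S\subset\P^n$ and a general line $\ell\subset S$. Put $\ell^\circ=\ell\setminus\Delta$, $Y=\pi^{-1}(\ell)$ and $Y^\circ=\pi^{-1}(\ell^\circ)$. The group $\pi_1(\ell^\circ)$ surjects onto $\Gamma$. The components of $\pi$ Poisson commute, so a symplectic leaf of dimension $2r$ has image of dimension at most $r$. Thus the image of $\mathrm{Sing}(X)$ has codimension at least $2$, and $Y$ is smooth.

\subsection*{Singular fibers}
Let $E$ be a component of the preimage of a prime divisor. Its class is a rational multiple of $F$, so by \eqref{eq:star} it is linearly equivalent to an integral multiple of $F$. Hence $E$ is a pullback. Therefore \emph{the pullback of every prime divisor is reduced and irreducible}.

As in \cite[Corollary 1.2]{KOS}, it follows that the fiber $X_z$ over a general point $z$ of a component of $\Delta$ has type I, II, III or IV in the sense of \cite{HO}. Let $T$ be its local monodromy. Define
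\[
U=(T-1)V,\qquad k=[\,U\cap\Lambda:(T-1)\Lambda\,],\qquad \theta(U\cap\Lambda,\Lambda)=N\Z\quad(N>0).
\]
We add a subscript to indicate the point or the component of $\Delta$. We use the following description, see \cite{HO,Kim1,Kim2} and \cite[\S2.2]{FWZa}.
\begin{itemize}
\item The fiber has $k$ components, $k$ being the order of the component group of the Néron model. By the irreducibility above, they are permuted transitively as $z$ moves.
\item In type I we have $U\cap\Lambda=\Z\delta$ and $Tx=x\pm\frac kN\theta(x,\delta)\delta$. The fiber is a cycle of $k$ $\P^1$-bundles over abelian varieties, glued along sections.
\item In types II, III, IV we have $\dim U=2$, and $T$ has order $6,4,3$ respectively. Then $U\cap\Lambda=\Z[T]\delta$ for some $\delta$, and $k$ divides $\det(T-1|_U)\in\{1,2,3\}$.
\end{itemize}
In the last case the operator $2-T-T^{-1}$ is self-adjoint, maps $\Lambda$ to $U\cap\Lambda$, and acts on $U$ as the scalar $\det(T-1|_U)$. Hence
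\begin{equation}\label{eq:additive}
\theta(\delta,T\delta)\ \text{ divides }\ \det(T-1|_U)\,N .
\end{equation}
In all cases we get $6N(U\cap\Lambda^\vee)\subset\Lambda$.

We also use the following standard fact, see \cite[\S6.3]{dCKS}. Suppose that $y\in\Lambda$ is invariant over an open subset of $\P^n$ with smooth preimage. Then $y$ defines a holomorphic $1$-form on this subset, whose Hamiltonian flow is a fiberwise circle action with orbits of class $y$.

\begin{lem}\label{lem:section}
We have $\Lambda=\sum_{z\in\ell\cap\Delta}(U_z\cap\Lambda)$ and $H_1(Y,\Z)=0$. Moreover $Y\to\ell$ has a continuous section $s$ that is holomorphic near the singular fibers.
\end{lem}
\begin{proof}
Since $X_z$ is reduced, the map $\Lambda\to H_1(X_z,\Z)$ is onto. Its kernel $\Lambda_z$ lies between $(T_z-1)\Lambda$ and $U_z\cap\Lambda$. Choose a small enough open set $B\subset\P^n$ whose complement has codimension at least $2$, and put $X_B=\pi^{-1}(B)$. Consider the exact sequence
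\[
H^1(X_B,\Z/p)\to H^0(B,R^1\pi_*\Z/p)\to H^2(B,\Z/p)\to H^2(X_B,\Z/p).
\]
By \eqref{eq:star} the first group vanishes and the last map is injective. A character $\Lambda\to\Z/p$ that kills every $\Lambda_z$ lies in the second group, so it is zero. Hence $\Lambda=\sum\Lambda_z$ and $H_1(Y,\Z)=0$.

Choose local holomorphic sections near the singular fibers. The obstruction to extending them continuously lies in $\Lambda/I\Lambda$. Let $v\in V$ satisfy $(T_z-1)v\in\Lambda$. We can translate the section at $z$ by the torsion section $v$ over the punctured disc, and the result extends by properness. This changes the obstruction by $(T_z-1)v$, which is an arbitrary element of $U_z\cap\Lambda$. So the obstruction can be killed.
\end{proof}

\subsection*{Heights}
The next lemma is a variant of \cite[\S4]{FWZa} and \cite[Proposition 8.1]{GG}.

\begin{lem}\label{lem:height}
Let $\Lambda'\subset V$ be any $\Gamma$-invariant lattice.
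\begin{enumerate}
\item Take any line that meets the smooth locus of $\pi$. For a point $z$ on it, choose $\nu_z$ such that $T_z^{\nu_z}$ is unipotent. Let $r_z$ be the rank of $T_z^{\nu_z}-1$, and let $\varphi_z$ be the order of the torsion of $\Lambda'/(T_z^{\nu_z}-1)\Lambda'$. Then
\[
\sum_{r_z>0}\varphi_z^{1/r_z}/\nu_z\leq Cn .
\]
\item On the general line $\ell$ we have $\sum_{z\in\ell\cap\Delta}[\,U_z\cap\Lambda':(T_z-1)\Lambda'\,]\leq Cn$.
\end{enumerate}
\end{lem}
\begin{proof}
By adjunction $\pi_*\omega_{Y/\ell}$ has degree $n+1$. This degree is the stable height $h\geq0$ of the family, plus $\frac16,\frac14,\frac13$ for each fiber of type II, III, IV. So $h\leq n+1$, and there are at most $6(n+1)$ such fibers. Each of them contributes at most $3$ to the sum in (2). Thus (2) follows from (1).

The stable height is the degree of the period map with respect to an ample class on the Baily--Borel compactification. It can only drop when the line specializes, and it is invariant under isogeny. So the family $A'$ with lattice $\Lambda'$ has stable height at most $n+1$ on every line.

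By Zarhin's trick $(A'\times A'^\vee)^4$ is principally polarized. After a base change of ramification $\nu_z$, its monodromy pairing at $z$ has rank $8r_z$ and determinant $\varphi_z^8$. By de Jong and Shokrieh \cite[(1.12)]{dJS}, the height of a semistable principally polarized family is at least an absolute constant times the sum of the tropical moments of its monodromy pairings. The tropical moment of a lattice of rank $r$ is the mean of $|x|^2$ on its Voronoi cell. Comparison with a ball shows that it is at least $\det^{1/r}/(2\pi e)$. This gives (1).
\end{proof}

\subsection*{Parabolic cohomology}
Let $j:\ell^\circ\to\ell$ be the inclusion and put $\HH=H^1(\ell,j_*V)$. This is the image of $\ker(H^2(Y,\Q)\to H^2(A,\Q))$ in $H^1(\ell^\circ,V)\subset H^2(Y^\circ,\Q)$. It is a Hodge structure of weight two, polarized by a symmetric form $\langle\ ,\ \rangle$ induced by $\theta$. By duality, its elements are represented by $1$-cycles on $\ell^\circ$ with coefficients in $V$. Let $W$ be the monodromy group of $H^2(Y,\Z)$ as $\ell$ varies.

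For smooth $X$, the following proposition is contained in \cite[\S2]{FWZb} under the standing assumptions made there. We adapt that proof.

\begin{prop}\label{prop:lattice}
The representation $V_\R$ of $\Gamma$ is irreducible, and $W$ is finite. There is an orthogonal decomposition $\HH=H^2_\tr\oplus\HH_\var$, where $\HH_\var$ is definite, has dimension at most $Cn$ and has no invariants. The representation $\HH_\var\otimes\R$ of $W$ is irreducible or zero.
\end{prop}
\begin{proof}
The exceptional divisors of a resolution of $X$ miss $Y$. By the invariant cycle theorem, $\theta$ is therefore the only invariant alternating form up to scale, and $H^2(Y,\Q)^W$ is the image of $H^2(X,\Q)$.

If the semisimple representation $V_\R$ were reducible, it would then be $E\oplus E^\vee$ with $E$ isotropic and invariant. A local monodromy $T$ would have $T-1$ of rank one on $E$ and of rank two on $V$. Its eigenvalues would be real, which is impossible in types II--IV.

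Near $\ell$ we have $R^i\pi_*\O_X\cong\Omega^i_{\P^n}$ by \cite{Mat,Schn}. Hence
\[
h^2(\O_Y)=h^1(\Omega^1_{\P^n}|_\ell)+h^0(\Omega^2_{\P^n}|_\ell)=1 .
\]
As $\sigma|_Y\neq0$, the non-invariant part of $H^2(Y,\Q)$ has type $(1,1)$. This gives the finiteness of $W$, the decomposition and the definiteness. The dimension is bounded by Lemma \ref{lem:height}.

As $\ell$ varies in $S$, the spaces $\HH\otimes\R$ are the generic stalks of the Radon transform of the simple perverse sheaf $IC_S(V_\R)$. By \cite[Theorems 5.3 and 5.5]{Bry}, this transform has exactly one non-constant simple summand. The constant part of $\HH$ comes from $IH^1(S,V)$. By weak Lefschetz this group equals $IH^1(\P^n,V)$, so the constant part is $W$-invariant. The irreducibility follows.
\end{proof}

We choose the sign of the form so that $\HH_\var$ is positive definite. Call a disc $D\subset\ell$ \emph{small} if $H^2_\tr$ restricts to zero on $\pi^{-1}(D)$. This holds if $D$ lies in a sufficiently small ball around some point of $\P^n$. \emph{A cycle supported in a small disc lies in $\HH_\var$}, since it is orthogonal to $H^2_\tr$.

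For $b\in\P^n$, let $\BB$ be a small ball around $b$ and let $\Gamma_b$ be the monodromy group of $\BB\setminus\Delta$. Let $T_b\in\Gamma_b$ be the monodromy around $b$ on a general line through $b$.

\begin{lem}\label{lem:local}
\leavevmode
\begin{enumerate}
\item Let $D\subset\ell$ be a small disc and let $y\in V$ be invariant along $\partial D$. Then $y=y'+y''$, with $y'$ invariant over $D$ and $y''$ invariant over $\ell\setminus D$.
\item For every $b$ we have $V^{T_b}=V^{\Gamma_b}$.
\item For every resolution $\widetilde X\to X$, restriction to a general fiber gives
\[
H^1(X_b,\Z)=H^1(\widetilde X_\BB,\Z)=(\Lambda^\vee)^{\Gamma_b}.
\]
\item If $b\in S$, then $(T_b^{120}-1)^2=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The cycle $\partial D\otimes y$ lies in $\HH_\var$ and has self-intersection zero. So it vanishes, and the Mayer--Vietoris sequence of $j_*V$ gives the claim.

(2) Take $\ell$ close to a general line $\ell_b$ through $b$, and put $D=\ell\cap\BB$. By the local Lefschetz theorem the monodromy group over $D$ is $\Gamma_b$. The monodromy group over $\ell\setminus D$ is that of $\ell_b$. It is normal in $\Gamma$, because $\ell_b$ is a general fiber of the projection from $b$. Its space of invariants is therefore $0$ or $V$. In the second case $\ell\cap\Delta\subset D$, so that all of $\HH$ is supported in $D$. This is absurd, since $H^2_\tr\neq0$. Hence $y''=0$ in (1).

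(3) The first equality holds because $X$ has rational singularities. Removing from $\widetilde X_\BB$ the preimage of a subset of codimension two of $\BB$ does not change $H^1$. Indeed, the divisors removed are exceptional over $X$, so their classes are linearly independent. The rest of $\BB$ is $2$-connected, and over it $R^1\pi_*\Z$ is the sheaf of local invariants of $\Lambda^\vee$. The Leray spectral sequence gives the second equality.

(4) Hamiltonian flows give an action of $\CC^n=T_b^*\P^n$ on $X_b$. Apply Sard's theorem on each symplectic leaf. It shows that the points where the action has rank at most $n-3$ have image of dimension at most $n-3$. The plane $S$ avoids this image, so all stabilizers on $X_b$ have dimension at most $2$.

Let $Z$ be the normalization of a component of $X_b$, and let $L$ be an ample line bundle. The homomorphism $\CC^n\to\Pic^0(Z)$ given by $t\mapsto t^*L\otimes L^{-1}$ factors through $\Pic^0(X_b)$. The identity component of its kernel has a fixed point by Borel's theorem, so it has dimension at most $2$. Thus $\Pic^0(X_b)$ has an abelian quotient of dimension at least $n-2$, and $b_1(X_b)\geq2n-4$.

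By (3), $T_b-1$ has rank at most $4$. The eigenvalues of $T_b$ are therefore roots of unity of degree at most $4$, and their orders divide $120$. Its Jordan blocks have size at most $2$ by the monodromy theorem.
\end{proof}

\section{Monodromy of the polarization kernel}\label{sec:kernel}

Let $H\subset\Delta$ be a hyperplane, and take $\ell\subset S$ close to the line $H\cap S$. Apart from $z_0=\ell\cap H$, the points of $\ell\cap\Delta$ lie in small discs $D_x$. There is one disc near each special point $x$ of $H\cap S$.

The meridian $T$ of $H$ is central in the monodromy group of $\ell\setminus\bigcup D_x$. So the spaces $U$ form a local system there. The monodromy along $\partial D_x$ acts on $U$ by a root of unity $\zeta_x\in\Z[T|_U]$, and
\begin{equation}\label{eq:product}
T\cdot\prod_x\zeta_x=1\quad\text{on }U .
\end{equation}

\begin{defn}
A component of $\Delta$ is \emph{bad} if it is a hyperplane with $\zeta_x\in\{1,T^{-1}|_U\}$ for all $x$. All other components are \emph{good}.
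\end{defn}

A \emph{thimble} is an arc ending at a point $z\in\ell\cap\Delta$, with a coefficient $u\in U_z$. We regard it as a chain in $\ell^\circ$ by closing it with a tiny loop around $z$ whose coefficient lies in $(T_z-1)^{-1}u$.

\begin{lem}\label{lem:short}
For every good component $\Delta_i$ there is a nonzero class $\alpha_i\in\HH_\var$ with the following properties.
\begin{enumerate}
\item It is represented by loops and by thimbles ending on $\Delta_i$, all with coefficients in $\Gamma$-translates of $U_i\cap\Lambda$.
\item We have $\langle\alpha_i,\alpha_i\rangle\leq8N_i$. In type I we have $\langle\alpha_i,\alpha_i\rangle\leq4N_i/k_i$.
\end{enumerate}
\end{lem}
\begin{proof}
We may construct the class on any general line and transport it to $\ell$. Consider two disjoint discs with boundary monodromies $T$ and $T'$, both inside one small disc. Suppose that
\[
u:=(T'-1)y=(1-T^{-1})x .
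\]
Then the two boundary loops, with coefficients $x$ and $y$, form a cycle $\alpha\in\HH_\var$. By Meyer's formula \cite{Mey}, $\langle\alpha,\alpha\rangle=\pm\theta(u,x+y)$.

If $\Delta_i$ is not a hyperplane, take a line close to a general tangent line of $\Delta_i\cap S$. It meets $\Delta_i$ in two nearby points, and $T'=T$. Choose $u=\delta$. Then $\alpha$ is a difference of two thimbles.

If $\Delta_i$ is a hyperplane, choose a special point with $\zeta\notin\{1,T^{-1}|_U\}$. Take a line very close to $\Delta_i\cap S$, with $z_0$ near this point. Use a disc around $z_0$ and the disc of the special point. Choose $y=\delta$, so that $u=(\zeta-1)\delta$. Then $\alpha$ is the sum of a thimble and a loop.

In type I the self-intersection is $2N/k$ in the first case. In the second case $\zeta=-1$, and it is $4N/k$.

In types II--IV identify $U_\R$ with $\CC$ by $\delta\mapsto1$. Then $T$ becomes a root of unity, and $\theta(a,b)=\theta(\delta,T\delta)\operatorname{Im}(\bar ab)/\operatorname{Im}T$. Put $\zeta=T$ in the first case. In both cases we may take
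\[
x+y=\frac{T\zeta-1}{(T-1)(\zeta-1)}\,u ,
\]
and the fraction is nonzero and purely imaginary. So $\alpha\neq0$. We have $|u|\leq2|\zeta-1|^{1/2}$ in the first case and $u=\zeta-1$ in the second; more precisely $|u|^2/|\zeta-1|\leq2$ in both. By \eqref{eq:additive},
\[
\langle\alpha,\alpha\rangle\leq N\cdot\frac{|T-1|}{|\operatorname{Im}T|}\cdot|T\zeta-1|\cdot\frac{|u|^2}{|\zeta-1|}\leq8N .\qedhere
\]
\end{proof}

The next two lemmas deal with the bad components.

\begin{lem}\label{lem:kone}
A bad component $H$ of type I has $k=1$.
\end{lem}
\begin{proof}
Let $H^\circ$ be the line $H\cap S$ with small discs around its special points removed. All the $\zeta_x$ equal $1$. So $\delta$ is invariant over a tube around $H^\circ$, and it defines a circle action there. For a loop $\gamma$ over the tube put
\[
\eta(\gamma)=\int_{S^1\cdot\gamma}\Theta .
\]
Let $Z$ be the union of the singular loci of the fibers over $H^\circ$. On each of the abelian varieties that make up $Z$, the circle acts by translations with rationally null-homologous orbits. So it fixes $Z$ pointwise, and $\eta$ is also defined on paths with ends in $Z$.

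The form $\theta(\delta,\cdot)$ orients the cycle of components of a fiber $X_z$. Monodromy along $H^\circ$ preserves this orientation and is transitive on the components. It therefore acts through the full group of rotations of the cycle. Consequently $\eta$ takes the same value $r$ on every path that crosses one component in the positive direction. It follows that $\eta(H_1(X_z,\Z))=kr\Z$. Moreover $r\neq0$, because $\eta=\pm\theta(\delta,\cdot)$ on $\Lambda$.

Take a loop in $H^\circ$ that rotates the cycle by one step. Lift it to a path in $Z$, and close this path across one component. We obtain a loop on which $\eta=\pm r$.

On the other hand, the first homology of the preimage of the tube is generated by $H_1(X_z,\Z)$ and the loops $s(\partial D_x)$, where $s$ is the section of Lemma \ref{lem:section}. Write $\delta=y'+y''$ as in Lemma \ref{lem:local}(1) for the disc $D_x$. A multiple of $y'$ defines a circle action over $D_x$. So the torus that it sweeps along $s(\partial D_x)$ bounds the chain swept along $s(D_x)$. The same holds for $y''$ over $\ell\setminus D_x$. Thus $\eta(s(\partial D_x))=0$. We conclude that $r\in kr\Z$, so $k=1$.
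\end{proof}

\begin{lem}\label{lem:bad}
Let $Q$ be a quotient $\Gamma$-module of an invariant lattice in $V$. If the meridians of all good components act trivially on $Q$, then $M\,I^2Q=0$.
\end{lem}
\begin{proof}
Put $P(t)=\big((t^{120}-1)/(t-1)\big)^2$, so that $M=6P(1)$. Let $x\in S$ and $g,g'\in\Gamma_x$. Taking orthogonal complements in Lemma \ref{lem:local}(2) gives $(g-1)V\subset(T_x-1)V$. By parts (4) and (2) of that lemma, $P(T_x)$ maps this space into $V^{T_x}=V^{\Gamma_x}$. Hence
\begin{equation}\label{eq:localrelation}
(g'-1)\,P(T_x)\,(g-1)=0 .
\end{equation}

On $S$, the module $Q$ is a local system on the complement of the bad lines. Let $H$ be a bad component and $x$ a special point of $H\cap S$. In the local fundamental group of this line arrangement at $x$, the loop $T_x$ is the product of a meridian $T$ of $H$ and of $\partial D_x$. Suppose that $T\zeta_x=1$ on $U$. Then $T_x$ acts trivially on $(T-1)Q$, and \eqref{eq:localrelation} shows that $P(1)(T-1)Q$ is fixed by $\Gamma_x$.

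If $H$ has type I, this applies to every $x$. So the elements of $P(1)(T-1)Q$ are invariant over the whole line $\ell$. Hence they are fixed by $\Gamma$.

If $H$ has type II--IV, it applies to at least one $x$, by \eqref{eq:product}. So $P(1)(T-1)^2Q=0$. Since $6(T-1)\in(T-1)^2\Z[T]$, we get $M(T-1)Q=0$.

The subgroups $(T-1)Q$ generate $IQ$, so the lemma follows.
\end{proof}

\begin{prop}\label{prop:kernel}
Good components exist, and $N_i$ divides $N_1$ for each of them. The least common multiple of the $k_i$, over all components of $\Delta$, is at most $Cn$. Moreover Theorem \ref{thm:main}(1) holds.
\end{prop}
\begin{proof}
Let $\Lambda_0\subset\Lambda$ be the submodule generated by the $U_i\cap\Lambda$ with $\Delta_i$ good, and put $Q=\Lambda/\Lambda_0$. By Lemma \ref{lem:section}, $Q$ is generated by the groups $U_z\cap\Lambda$ of the bad components. For these $k_z$ divides $6$, by Lemma \ref{lem:kone}. Thus $6Q\subset IQ$, and $36MQ=0$ by Lemma \ref{lem:bad}. In particular good components exist. Since $\theta$ is primitive, the greatest common divisor of their $N_i$ divides $36M$.

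Let $\Delta_i\neq\Delta_j$ be good. By Proposition \ref{prop:lattice} there is $w\in W$ with $\langle\alpha_i,w\alpha_j\rangle\neq0$. The thimbles of these two cycles end at different points. So the intersection number is a sum of terms $\pm\theta(u,u')$, with $u$ in a translate of $U_i\cap\Lambda$ and $u'$ in a translate of $U_j\cap\Lambda$. It is therefore divisible by both $N_i$ and $N_j$. The Cauchy--Schwarz inequality gives
\[
\lcm(N_i,N_j)^2\leq\langle\alpha_i,\alpha_i\rangle\langle\alpha_j,\alpha_j\rangle\leq64\,N_iN_j .
\]
So $N_i/\gcd(N_i,N_j)\leq64$, and $N_i$ divides $\lcm(1,\dots,64)\,N_j$ for every good $\Delta_j$. Hence $N_i$ divides $N_1$.

The same inequality gives $k_i\leq32$ if there are at least two good components. If there is only one, then $k_i\leq Cn$ by Lemma \ref{lem:height}. This proves the assertion on the $k_i$.

For a meridian $T$ of a good component, $(T-1)\Lambda^\vee$ lies in $\Lambda^\vee\cap\frac1{6N_1}\Lambda$. Applying Lemma \ref{lem:bad} to the quotient of $\Lambda^\vee$ by this lattice gives $N_0I^2K=0$. If there are no bad components, we get $N_0IK=0$ directly.

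Finally put $\Lambda'=\Lambda+I\Lambda^\vee$. The group $IK/I^2K$ is generated by the images of the groups $(U_z\cap\Lambda')/(T_z-1)\Lambda'$ for $z\in\ell\cap\Delta$. The sum of their orders is at most $Cn$ by Lemma \ref{lem:height}, so the product of their orders is at most $e^{Cn}$. Since $|I^2K|\leq N_0^{2n}$, we obtain $|IK|\leq C^n$. The subgroup $K^\Gamma$ is the annihilator of $IK$ for the Weil pairing, so its index is $|IK|$.
\end{proof}

\section{Degree of the polarization}

It remains to bound the constant part of $K$. In the singular case we do so by finding fixed points.

\begin{prop}\label{prop:singular}
The exponent of $K$ is at most $e^{Cn^2}$. Hence $d\leq e^{Cn^3}$.
\end{prop}
\begin{proof}
Let $g\in K^\Gamma$. Translation by $g$ along the fibers is a birational automorphism of $X$ of finite order. It acts trivially on $\HH$, so it preserves $\sigma$. Choose a resolution $\widetilde X\to X$ on which it is regular. Its trace on $H^*(\widetilde X,\O)$ is $n+1$. By the holomorphic Lefschetz formula it has a fixed point, lying over some $b\in\P^n$.

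Let $y\in(\Lambda^\vee)^{T_b}$. By Lemma \ref{lem:local}(2) and (3), $y$ is a $g$-invariant integral class on $\widetilde X_\BB$. Represent it by a $g$-invariant closed $1$-form. The integral of this form from $p$ to $gp$ is a constant function of $p$ with values in $\R/\Z$. It vanishes at the fixed point, and it equals $\theta(y,g)$ on a general fiber. So $\theta(y,g)\in\Z$ for all such $y$. This means that $g$ has a representative
\[
v\in\Lambda^\vee\cap(T_b-1)V .
\]

Let $\nu$ be the order of the semisimple part of $T_b$. A root of unity of degree $e$ has order at most $3^e$, so $\nu\leq3^{2n}$. Let $\varphi$ be the order of the torsion of $\Lambda^\vee/(T_b^\nu-1)\Lambda^\vee$. Lemma \ref{lem:height}(1), applied to a general line through $b$, gives $\varphi\leq(Cn\nu)^n$.

The element $(1+T_b+\dots+T_b^{\nu-1})v$ lies in $\Lambda^\vee\cap(T_b^\nu-1)V$, and it is congruent to $\nu v$ modulo $I\Lambda^\vee$. Hence $\varphi\nu g\in IK$. The exponent of $K^\Gamma$ is therefore at most $e^{Cn^2}|IK|$. Proposition \ref{prop:kernel} completes the proof.
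\end{proof}

In the smooth case the Riemann-Roch polynomial gives a better bound. The computation of $c_2$ below follows Sawon \cite{Saw08}.

\begin{prop}\label{prop:smooth}
If $X$ is smooth, then $d\leq(72N_1)^n\,n!$.
\end{prop}
\begin{proof}
By Nieper-Wißkirchen \cite{Nie} there is a positive multiple $\lambda$ of $q$ such that
\[
\int_X\mathrm{td}(X)^{1/2}e^\alpha=a\,(1+\lambda(\alpha))^n,\qquad a=\int_X\mathrm{td}(X)^{1/2}>0 .
\]
Jiang \cite{Jia} deduced from the positivity of the Riemann-Roch polynomial that $a<1$. Take $\alpha=s\Theta+tF$ and write $\lambda(\alpha)=\lambda(\Theta)s^2+\kappa st$. Comparing the coefficients of $s^nt^n$ and of $s^{n-1}t^{n-1}$, we find
\begin{equation}\label{eq:kappa}
d=n!\,a\,\kappa^n,\qquad\frac1\kappa=\frac{c_2(X)\cdot\Theta^{n-1}\cdot F^{n-1}}{24\,(n-1)!\,d}.
\end{equation}

The critical scheme $Z$ of $Y\to\ell$ has codimension two. So the Hamiltonian vector fields give an exact sequence
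\[
0\to\pi^*\Omega^1_{\P^n}|_Y\to T_Y\to\pi^*T_\ell\to\pi^*T_\ell|_Z\to0 .
\]
The normal bundle of $Y$ comes from $\ell$, and bundles pulled back from a curve have $\mathrm{ch}_2=0$. Hence $c_2(X)|_Y=[Z]$.

Let $Z'$ be a reduced component of $Z$ over a point $z$ of a good component. It is an abelian variety of dimension $n-1$, and an orbit of the real torus generated by the invariant lattice $\Lambda\cap U^\perp$. Moving this orbit to a smooth fiber identifies $H_1(Z',\Q)$ with $U^\perp/(U\cap U^\perp)$, and $\Theta|_{Z'}$ with $\theta$. The lattice $H_1(Z',\Z)$ maps into $H_1(X_z,\Z)/\mathrm{torsion}=\Lambda/(U\cap\Lambda)$.

In type I it is therefore contained in $(\Lambda\cap\delta^\perp)/\Z\delta$, where $\theta$ has Pfaffian $d/N$. In the other types it is contained in the projection of $\Lambda$ to $U^\perp$, where the Pfaffian is $d/|\theta(\delta,T\delta)|\geq d/3N$. Thus $\Theta^{n-1}\cdot Z'\geq(n-1)!\,d/3N_1$. Now \eqref{eq:kappa} gives $\kappa\leq72N_1$, and the bound on $d$ follows.
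\end{proof}

\section{Extension of the polarization}\label{sec:index}

We will use the following remark. If $Z^\circ$ is a Zariski open subset of a smooth variety $Z$, then
\begin{equation}\label{eq:residue}
H^2(Z,\Z)\to H^2(Z^\circ,\Z)\ \text{ has torsion-free cokernel.}
\end{equation}
Indeed, taking residues embeds the cokernel in the first integral cohomology of the smooth part of the boundary divisor. So an integral class extends as soon as it extends rationally.

\begin{prop}\label{prop:index}
Some class in $H^2(X_\reg,\Z)$ restricts to $m\theta$ on $A$, with $0<m\leq n^C$. Rationally this class comes from $H^2(X,\Q)$.
\end{prop}
\begin{proof}
Let $k\leq Cn$ be the least common multiple of the $k_i$.

\smallskip
\emph{Step 1: $2\theta$ extends to a class $\xi\in H^2(Y,\Z)$.}
Since $\ell^\circ$ is an affine curve, $\theta$ lifts to a class $\theta'\in H^2(Y^\circ,\Z)$. Let $\iota$ be the fiberwise inversion of $Y^\circ$ with respect to the section $s$. It acts by $-1$ on $H^1(\ell^\circ,V)$, so
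\[
\theta'+\iota^*\theta'=\Theta+\iota^*\Theta\quad\text{in }H^2(Y^\circ,\Q).
\]
Near the singular fibers $\iota$ is bimeromorphic, so the right hand side extends to $Y$. By \eqref{eq:residue} the left hand side extends integrally.

\smallskip
\emph{Step 2: removing the variable part.}
Let $\alpha=\alpha_i$ be the class of a good component. Put $O=W\alpha$ and $\rho=\dim\HH_\var$. The class $k_i\alpha$ is represented by a compact cycle in $\ell^\circ$ with coefficients in $\Lambda$. So the products $\langle\beta,\beta'\rangle$ with $\beta,\beta'\in O$ lie in $(N_i/k_i)\Z$. By Lemma \ref{lem:short} they have absolute value at most $24N_i/k_i$. For $\beta\neq\beta'$ they therefore take at most $48$ values $t$.

For $\beta\in O$ the polynomial $x\mapsto\prod_t(\langle x,\beta\rangle-t)$ vanishes on $O\setminus\{\beta\}$ but not at $\beta$. These polynomials are linearly independent. As in \cite{DGS}, we get $|O|\leq(\rho+1)^{48}$.

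Let $u\in\HH$ be the class of $\xi-2\Theta$, and let $u_\var$ be its component in $\HH_\var$. Lift $k\alpha$ to an integral $2$-cycle $\tilde\alpha$ in $Y^\circ$. For $\beta=w\alpha$, the invariance of $\Theta$ gives
\[
\langle u,k\beta-k\alpha\rangle=\pm\,\xi\cdot(w\tilde\alpha-\tilde\alpha)\in\Z .
\]
We have $\sum_{\beta\in O}\beta=0$. By Proposition \ref{prop:lattice}, the self-adjoint operator $\sum_\beta\langle\cdot,\beta\rangle\beta$ is a scalar on $\HH_\var$. Computing its trace, we obtain
\[
\rho\sum_{\beta\in O}\langle u,k\beta-k\alpha\rangle\,k\beta=h\,u_\var,\qquad h=k^2\,|O|\,\langle\alpha,\alpha\rangle .
\]
Here $h$ is a positive integer, and $h\leq n^C$ by Proposition \ref{prop:kernel}.

Each $k\beta$ comes from $H^1_c(\ell^\circ,\Lambda^\vee)$. Hence it comes from a class in $H^2_c(Y^\circ,\Z)$, which we extend by zero to $Y$. Subtract the corresponding combination of these classes from $h\xi$. We obtain $\xi_1\in H^2(Y,\Z)$ that restricts to $2h\theta$, and such that $(w-1)\xi_1$ vanishes in $H^2(Y^\circ,\Q)$ for all $w\in W$.

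\smallskip
\emph{Step 3: removing the vertical part.}
The torsion of $H^2(Y^\circ,\Z)$ is dual to $\Lambda/I\Lambda$, which is killed by $k$. So $w\mapsto(w-1)k\xi_1$ is a cocycle with values in the span of the components of the singular fibers. Modulo $F$ this span is $R=\bigoplus_zR_z$, where $R_z=\Z^{k_z}/\Z(1,\dots,1)$.

By Shapiro's lemma, $H^1(W,R)$ is a sum of groups $H^1(W_z,R_z)$, where $W_z$ is the stabilizer of $R_z$. Since $W_z$ is finite and $R_z$ is torsion-free, this cohomology group depends only on the image of $W_z$ in $\mathrm{Aut}(R_z)$. That image is induced by a subgroup of the dihedral group of order $2k_z$. So $2k$ kills $H^1(W,R)$.

Hence $2k^2\xi_1$ becomes invariant modulo $F$ after adding a vertical divisor. As $W$ is finite, the resulting class $\xi_2$ is invariant. It restricts to $m\theta$, with $m=4k^2h\leq n^C$.

\smallskip
\emph{Step 4: extension to $X_\reg$.}
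Let $X'$ be the blow-up of $X_\reg$ along the fiber $A$. It maps to the space $\P^{n-1}$ of lines through $\pi(A)$. A point $p\in A$ gives a section $\{p\}\times\P^{n-1}$ inside the exceptional divisor. Over a dense open subset of $\P^{n-1}$ we have a smooth proper family $X'^\circ$ with fiber $Y$.

This family has a section, and $H^1(Y,\Z)=0$. By the Leray spectral sequence, $\xi_2$ therefore lifts to a unique class in $H^2(X'^\circ,\Z)$ that vanishes on the section. Rationally $\xi_2$ comes from $H^2(X,\Q)$, and classes from $X$ vanish on the section. By uniqueness the lift extends rationally to $X'$, and by \eqref{eq:residue} it extends integrally.

The exceptional divisor of $X'$ restricts to $F$ on $Y$. Thus $\xi_2$ comes from $H^2(X_\reg,\Z)$. Rationally the class obtained differs from a class on $X$ by divisors, and these are $\Q$-Cartier.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
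Let $L$ be the class given by Proposition \ref{prop:index}. Then $q(L,F)>0$. After adding a multiple of $F$ we may assume that $0<q(L)\leq2q(L,F)$. The polarized Fujiki relation reads
\[
n!\,d\,m^n=\int_XL^n\cdot F^n=\frac{(n!)^2}{(2n)!}\,c_X\,\big(2q(L,F)\big)^n .
\]
Therefore
\[
\int_XL^{2n}=c_X\,q(L)^n\leq\frac{(2n)!}{n!}\,d\,m^n .
\]
By Theorem \ref{thm:main} this is at most $e^{Cn^3}$, and at most $n^{Cn}$ if $X$ is smooth.

The period map is surjective, by \cite[Theorem 1.1]{BL} for $b_2\geq5$ and by \cite{Huy} in the smooth case. So there is a locally trivial deformation on which $L$ spans the rational $(1,1)$-classes. By the projectivity criterion \cite{BL,Huy}, on this deformation $\pm L$ is the class of an ample Weil divisor. This proves (1).

For (2), a HK manifold with a nonzero isotropic class deforms to a projective one with a Lagrangian fibration. This follows from the SYZ theorem \cite{EM,OA1} and \cite[Corollary A.3]{EFGMS}. The base is $\P^n$ by \cite{OA2,Liu}; see \cite[\S2.1]{FWZb} for the case of arbitrary $b_2$. Condition \eqref{eq:star} holds by Example \ref{exmp:smooth}, so the computation above applies. Finally $c_X\leq L^{2n}$, because $q(L)\geq1$.
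\end{proof}

\end{document}
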